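\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{{\rm Per}_\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Optimal regularity for a fractional perimeter-Dirichlet functional]{Optimal regularity for\\ a fractional perimeter-Dirichlet integral functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimizers of the two-phase energy
$$\int_\Om|\nabla u|^2\,dx+\Per\big(\{u>0\},\Om\big)$$
are Lipschitz continuous, in every dimension and for every $\sigma\in(0,1)$, with an estimate whose constant depends only on the dimension. This settles a question left open by Caffarelli, Savin and Valdinoci. We deduce the sharp bound for the singular set of the free boundary, which is the same as for $\sigma$-minimal surfaces. We also show that $u$ is $C^{1,\beta}$ up to the boundary of each phase, singular points included.
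\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^n$ be a bounded domain, $n\ge2$, and let $\sigma\in(0,1)$. This paper is about the optimal regularity of the pairs $(u,E)$ that minimize
\begin{equation}\label{J}
J_\Om(u,E):=\int_\Om|\nabla u|^2\,dx+\Per(E,\Om),\qquad u\ge0\mbox{ in }E\cap\Om,\quad u\le0\mbox{ in }\Om\setminus E,
\end{equation}
when $u$ is prescribed on $\p\Om$ and $E$ is prescribed outside $\Om$. The second term is the fractional perimeter of \cite{crs},
$$\Per(E,\Om):=L(E\cap\Om,E^c)+L(E\setminus\Om,\Om\setminus E),\qquad L(A,B):=\int_{A\times B}\frac{dx\,dz}{|x-z|^{n+\sigma}},$$
and the sets that minimize this term alone are called $\sigma$-minimal. A minimizer $u$ is harmonic away from the free boundary $\p E$, where formally
\begin{equation}\label{EL}
\kappa_\sigma(y):=\int_{\R^n}\frac{\chi_{E^c}(x)-\chi_E(x)}{|x-y|^{n+\sigma}}\,dx=|\nabla u^+(y)|^2-|\nabla u^-(y)|^2 .
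\end{equation}

The functional \eqref{J} was introduced by Caffarelli, Savin and Valdinoci in \cite{csv}. They proved that $u\in C^{1-\sigma/2}$, which is the exponent given by scaling, and that $\p E$ is a $C^{1,\gamma}$ hypersurface outside a set of dimension at most $n-3$. The formal limits of \eqref{J} are the problem of \cite{ac,acf}, as $\sigma\to0$, and the area-Dirichlet problem of \cite{acks}, as $\sigma\to1$. Both have Lipschitz minimizers. Whether this is true for $\sigma\in(0,1)$ was left open in \cite[Sections 1 and 5]{csv}, and the question is raised again in \cite{dkv}. Versions of \eqref{J} with a fractional Dirichlet energy were studied in \cite{dsv,dv}, but as far as we know neither the exponent $1-\sigma/2$ nor the bound $n-3$ has been improved. Our first result answers the question.

\begin{theorem}\label{Lip}
Let $(u,E)$ be a minimizing pair in $B_1$. Then $u$ is locally Lipschitz continuous and
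\begin{equation}\label{lipest}
\|\nabla u\|_{L^\infty(B_{1/2})}\le C\,\|u\|_{L^2(B_1)},
\end{equation}
where $C$ depends only on $n$.
\end{theorem}

Minimizers need not be differentiable (see Remark \ref{notC1}), so this regularity is optimal. The constant is independent of $\sigma$ and of the exterior datum of $E$. Since \eqref{lipest} is homogeneous in $u$, it holds with the same constant if $\Per$ is multiplied by any positive number.

The blow-up limits of a minimizer are the \emph{minimizing cones} $(\bar u,\bar E)$, in which $\bar E$ is a cone and $\bar u$ is homogeneous of degree $1-\sigma/2$. It is asked in \cite[Section 5]{csv} whether $\bar u$ can be nonzero. By Theorem \ref{Lip} it cannot, and this identifies the critical dimension of the problem. Let $n_\sigma$ be the least dimension in which there is a $\sigma$-minimal cone, with nonempty boundary, that is not a half-space. Let $\Sigma$ be the set of free boundary points near which $\p E$ is not a $C^{1,\gamma}$ hypersurface.

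\begin{theorem}\label{Sing}
The minimizing cones are exactly the pairs $(0,\bar E)$ with $\bar E$ a $\sigma$-minimal cone. For any minimizing pair in $B_1$, the set $\Sigma$ is empty if $n<n_\sigma$, it is discrete if $n=n_\sigma$, and
$$\dim_{\HH}\Sigma\le n-n_\sigma\qquad\mbox{if } n\ge n_\sigma.$$
This bound is attained in every dimension $n\ge n_\sigma$.
\end{theorem}

We do not determine $n_\sigma$, which is an open problem on nonlocal minimal surfaces, but all that is known about it now applies to \eqref{J}. One has $n_\sigma\ge3$ by \cite{sv}, and $n_\sigma\ge8$ for $\sigma$ close to $1$ by \cite{cv}. Minimizing cones in $\R^3$ are stable, and smooth away from the vertex, so the recent preprint \cite{t} gives $n_\sigma\ge4$. The preprints \cite{np,dpw} show that the Simons cone is $\sigma$-minimal, first for $\sigma$ close to $1$ and then for all $\sigma$, and \cite{pal} gives $n_\sigma\le7$ for small $\sigma$. In particular, \emph{for every $\sigma$ the free boundary has no singular points in $\R^3$ and $\dim_\HH\Sigma\le n-4$ for $n\ge4$, while for $\sigma$ close to $1$ the sharp bound is $n-8$.} These preprints are not used in the proofs of our theorems.

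Inside each phase one can go beyond the Lipschitz bound, even at singular points.

\begin{theorem}\label{C1b}
Let $(u,E)$ be a minimizing pair in $B_1$. The restrictions of $\nabla u$ to $E\cap B_{1/2}$ and to $B_{1/2}\setminus\overline E$ extend to $C^\beta$ functions on the closures of these sets, and both extensions vanish on $\Sigma\cap B_{1/2}$. The exponent $\beta>0$ depends only on $n$ and $\sigma$, and the $C^\beta$ norms are bounded in terms of $n$, $\sigma$ and $\|u\|_{L^2(B_1)}$.
\end{theorem}

For the classical perimeter, the Lipschitz bound is obtained by comparing $u$ with a function of the distance to $\p E$, see \cite{acks,j,dpv,dlpv}, and we borrow this starting point. Those proofs use that a lower bound on the mean curvature gives an upper bound on the Laplacian of the distance. A lower bound on $\kappa_\sigma$ gives no such local information. Instead, we construct from $u$ an almost subharmonic function whose gradient is largest at a point of $\p E$. We then bound its weighted Dirichlet integral in two ways. The lower bound comes from Carleman's differential inequality, in the form used in \cite{fh,acf}, and the upper bound comes from the gradient constraint. The new observation is that both bounds involve the same quantity, namely the excess of $E$ over its complement on spheres, and that together they determine the sign of $\kappa_\sigma$. The argument also gives the following result, in which there is no minimality assumption.

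\begin{theorem}\label{Dom}
Let $\Lambda\ge0$ and let $E\subset\R^n$ be measurable, with $E\cap B_1$ open. Assume that $\kappa_\sigma(y)\ge-\Lambda$ at each $y\in\p E\cap B_1$ where $E$ has an interior tangent ball. If $v\in C(B_1)$ is nonnegative, harmonic in $E\cap B_1$ and zero in $B_1\setminus E$, then $v$ is locally Lipschitz continuous and
$$\|\nabla v\|_{L^\infty(B_{1/2})}\le C\,\|v\|_{L^2(B_1)},$$
where $C$ depends only on $n$, $\sigma$ and $\Lambda$.
\end{theorem}

The plan of the paper is the following. Section \ref{S2} collects what we need from \cite{csv} and states two estimates for the fractional curvature, whose proofs are deferred to Section \ref{S7}. Theorems \ref{Lip} and \ref{Dom} are proved in Section \ref{S3}, and Theorem \ref{Sing} in Section \ref{S4}. Section \ref{S5} contains a Liouville theorem in $\sigma$-minimal sets, from which we derive Theorem \ref{C1b} in Section \ref{S6}.

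\section{Estimates for the fractional curvature}\label{S2}

We use the notion of minimizer of \cite[Section 2]{csv}. A pair $(u,E)$, with $u\in H^1(\Om)$ and $E\subset\R^n$ measurable, is \emph{admissible} if the sign conditions in \eqref{J} hold a.e. It is \emph{minimizing} in $\Om$ if it has finite energy and $J_\Om(u,E)\le J_\Om(v,F)$ for all admissible $(v,F)$ with $v-u\in H^1_0(\Om)$ and $F\setminus\Om=E\setminus\Om$. It is minimizing in $\R^n$ if it is minimizing in every ball. Minimality passes to subdomains. It is preserved by translations, by the exchange $(u,E)\mapsto(-u,E^c)$ and by the rescalings
\begin{equation}\label{res}
u_r(x):=r^{\frac\sigma2-1}u(rx),\qquad E_r:=r^{-1}E .
\end{equation}
The pair $(0,E)$ is minimizing if and only if $E$ is $\sigma$-minimal.

For a minimizing pair, $\p E$ denotes the set of points $y$ such that both $E$ and $E^c$ have positive measure in every ball around $y$. Given the constant $\eps_0=\eps_0(n,\sigma)>0$ of \cite[Theorem 4.1]{csv}, we say that $E$ is \emph{flat} in $B_r(y)$ if, for some unit vector $e$,
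$$\{(x-y)\cdot e>\eps_0r\}\subset E\subset\{(x-y)\cdot e>-\eps_0r\}\quad\mbox{in }B_r(y).$$

\begin{prop}[\cite{csv}]\label{known}
Let $(u,E)$ be a minimizing pair in $B_1$. Then $u$ is continuous in $B_1$. If $0\in\p E$, the following statements hold.
\begin{enumerate}
\item[(a)] $\min\{|B_r\cap E|,|B_r\setminus E|\}\ge cr^n$ for $r\le r_0$. Here $c>0$ depends on $n$ and $\sigma$, and $r_0>0$ depends on $n$, $\sigma$ and an upper bound for $\|u\|_{L^2(B_1)}$.
\item[(b)] If $E$ is flat in $B_1$ and $|u|\le1$, then $\p E\cap B_{1/2}$ is a $C^{1,\gamma}$ graph. The exponent $\gamma\in(0,1)$ and the bound on the norm depend only on $n$ and $\sigma$.
\item[(c)] If $E$ has an interior tangent ball at $0$, then $\p E$ is a $C^{1,\gamma}$ graph near $0$ and
$$\kappa_\sigma(0)\ge|\nabla u^+(0)|^2-|\nabla u^-(0)|^2,$$
where each gradient is computed from the side of its own phase.
\item[(d)] Every sequence $r_k\to0$ has a subsequence along which $(u_{r_k},E_{r_k})$ converges to a minimizing cone.
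\end{enumerate}
\end{prop}

In the numbering of the arXiv version of \cite{csv}, the continuity and (a) are Theorem 1.1, and (b) is Theorem 4.1 with Proposition 4.3. Part (c) is Proposition 5.5 with Lemma 4.2, applied to $(-u,E^c)$. Part (d) is Proposition 5.4, whose proof applies to any sequence of radii.

By (a) the free boundary has measure zero. We always choose the representative of $E$ for which $E\cap\Om$ is open and $\p E\cap\Om$ is its topological boundary in $\Om$. Then $u^+$ is harmonic in $E\cap\Om$ and vanishes in $\Om\setminus E$, so it is subharmonic. The same holds for $u^-$ and $\Om\setminus\overline E$.

\begin{lemma}\label{cpt}
Let $(u_k,E_k)$ be minimizing in $B_{R_k}$, with $R_k\to\infty$, $0\in\p E_k$ and $u_k\to0$ locally uniformly. Along a subsequence, $E_k$ converges in $L^1_{\rm loc}$ to a set $F$ that is $\sigma$-minimal in $\R^n$, and $\p E_k\to\p F$ locally in Hausdorff distance. Each compact subset of $F$ (respectively, of $\R^n\setminus\overline F$) lies in $E_k$ (respectively, in $E_k^c$) for large $k$.
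\end{lemma}

\begin{proof}
We compare with $((1-\zeta)u_k,E_k\setminus B_R)$, where $\zeta$ is a cutoff function equal to $1$ in $B_R$. This shows that $\Per(E_k,B_R)$ is bounded for each $R$, so a subsequence converges in $L^1_{\rm loc}$. The limit $(0,F)$ is minimizing by \cite[Proposition 5.3]{csv}. The other statements follow from the density estimates (a), which are locally uniform in $k$.
\end{proof}

We set $\omega:=\HH^{n-1}(\p B_1)$ and denote the truncated curvature by
$$\kappa_\sigma^\rho(y):=\int_{B_\rho(y)}\frac{\chi_{E^c}(x)-\chi_E(x)}{|x-y|^{n+\sigma}}\,dx .$$
At a point with an interior tangent ball, $\kappa_\sigma$ and $\kappa^\rho_\sigma$ exist as principal values in $[-\infty,\infty)$, see Section \ref{S7}. The next lemma is our main tool.

\begin{lemma}\label{key}
Let $E$ be a measurable set that contains a ball $B_t(te_n)$, and let $0<R\le\infty$. Let $w\ge0$ be a Lipschitz function in $B_R$ such that
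$$|\nabla w|\le1,\qquad w=0\mbox{ a.e. in }E^c,\qquad w(0)=0,\qquad w(x)\ge x_n-o(|x|)\mbox{ as }x\to0 .$$
Assume that $\Delta w\ge f$ in the sense of distributions, where $f$ is bounded and
\begin{equation}\label{fcond}
\int_{B_r}w\,f\,|x|^{2-n}\,dx\ge0\qquad\mbox{for all }r<R.
\end{equation}
\begin{enumerate}
\item[(i)] If $R=2\rho<\infty$, then
$$\kappa^\rho_\sigma(0)\le\frac{\omega}{2(1+\sigma)}\;\rho^{-\sigma}\,\log\Big(\frac{2n}{\rho^2}\,\sup_{B_{2\rho}}w^2\Big).$$
\item[(ii)] If $R=\infty$, then $\kappa_\sigma(0)\le0$, with equality only if $E=\{x_n>0\}$ up to a null set.
\end{enumerate}
\end{lemma}

The remaining part of the curvature is trivially bounded by $\omega\rho^{-\sigma}/\sigma$. For minimizers we need a bound that does not degenerate as $\sigma\to0$.

\begin{lemma}\label{tail}
Let $(u,E)$ be a minimizing pair in $B_{2\rho}$, with $|E\cap B_\rho|\ge c_0\rho^n$ for some $c_0>0$. Then
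$$\int_{B_\rho^c}\frac{\chi_{E^c}-\chi_E}{|x|^{n+\sigma}}\,dx\le C\Big(\rho^{-\sigma}+\rho^{-2}\sup_{B_{2\rho}}(u^+)^2\Big),$$
where $C$ depends only on $n$ and $c_0$.
\end{lemma}

\section{Proof of Theorems \ref{Lip} and \ref{Dom}}\label{S3}

We first show that if a harmonic function is much larger than the distance to the boundary at one point, then there is a boundary point where its slope is large and the truncated curvature is very negative. In this section $C$ and $c$ denote positive constants that depend only on $n$.

\begin{prop}\label{point}
There is $c_0=c_0(n)>0$ such that for each $K\ge1$ there is $N=N(n,K)$ with the following property. Let $E$ be measurable, with $E\cap B_1$ open, and let $d$ be the distance to the complement of $E\cap B_1$. Let $v\in C(B_1)$ be harmonic in $E\cap B_1$ and zero in $B_1\setminus E$, with
$$0\le v\le M,\qquad v(0)>NM\,d(0).$$
Then there are $\rho\in(0,1/4)$ and $y\in\p E\cap B_{1/2}$ such that $E$ has an interior tangent ball at $y$, with inner normal $\nu$, and
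\begin{align}
&\kappa^\rho_\sigma(y)\le-K\rho^{-\sigma}\quad\mbox{for every }\sigma\in(0,1),\label{p1}\\
&|E\cap B_\rho(y)|\ge c_0\rho^n,\label{p2}\\
&p:=\liminf_{s\to0^+}\frac{v(y+s\nu)}s\ge K\max\Big\{M,\ \rho^{-1}\sup_{B_{2\rho}(y)}v\Big\}.\label{p3}
\end{align}
\end{prop}

\begin{proof}
We will choose first $\theta\in(0,1/2)$ small, depending on $n$ and $K$, and then $R$ large, depending on $n$, $K$ and $\theta$. We set $N:=2R$ and replace $v$ by $v(x/R)/M$ and $E$ by $RE$. Now $d$ is the distance to the complement of $E\cap B_R$, and
$$0\le v\le1\mbox{ in }B_R,\qquad v(0)>2d(0).$$
We look for $y\in B_{R/2}$ and $\rho<R/4$ that satisfy \eqref{p1}--\eqref{p3} with $M$ replaced by $1/R$.

\smallskip
\noindent{\it Step 1: the touching point.} Let
$$\psi(x):=\frac{8|x|^2}{R^2},\qquad Z:=1-\frac v2+\psi\ge\frac12,\qquad w_0:=-\log Z\le\log2 .$$
We have $w_0\le0$ outside $E\cap B_{R/4}$, and $w_0(0)\ge v(0)/2>d(0)$. Hence $w_0-d$ attains a positive maximum $a$ in $B_R$ at some $x_0\in E\cap B_{R/4}$. If $t:=d(x_0)>0$, then
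\begin{equation}\label{at}
a+t=w_0(x_0)<1 .
\end{equation}
Let $y\in\p E$ be a point with $|y-x_0|=t$. The ball $B_t(x_0)\subset E$ is tangent at $y$, with inner normal $\nu=(x_0-y)/t$.

\smallskip
\noindent{\it Step 2: a sup-convolution.} Define
$$w(x):=\sup_{z\in B_R}\big(w_0(z)-a-|x-z|\big)^+ .$$
Since $w_0(z)-a\le d(z)\le d(x)+|x-z|$, with equality in the first inequality at $z=x_0$, we get
\begin{equation}\label{wprop}
|\nabla w|\le1,\qquad 0\le w\le\min\{d,1\},\qquad w(x)\ge t-|x-x_0| .
\end{equation}
In particular $w$ vanishes outside $E$, $w(y)=0$, and $w(x)\ge(x-y)\cdot\nu-o(|x-y|)$ near $y$.

Only the points with $|x-z|\le1$ contribute to the supremum, so in $B_{R/2}$
$$e^{-w(x)}=\min\Big\{1,\ \inf_{|\xi|\le1}e^{a+|\xi|}Z(x+\xi)\Big\}.$$
Since $v$ is subharmonic, $\Delta Z\le16nR^{-2}$. Thus each function of $x$ on the right has Laplacian at most $16ne^2R^{-2}$. A continuous infimum of superharmonic functions is superharmonic, so the same bound holds for $\Delta e^{-w}$. As $w$ is Lipschitz, $\Delta e^{-w}=e^{-w}(|\nabla w|^2-\Delta w)$ in the sense of distributions. Therefore
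\begin{equation}\label{weq}
\Delta w\ge|\nabla w|^2-\delta\quad\mbox{in }B_{R/2},\qquad\delta:=16ne^3R^{-2}.
\end{equation}

\smallskip
\noindent{\it Step 3: choice of $\rho$.} Let $m(r)$ be the maximum of $w$ on $\overline{B_r(y)}$. By \eqref{wprop}, $m(r)=r$ for $r\le t$ and $m(r)\le1$ for all $r$. Let $2\rho$ be the first $r>0$ at which $m(r)=\theta r$. Then
\begin{equation}\label{stop}
m(r)\ge\theta r\ \mbox{ for }r\le2\rho,\qquad t\le m(2\rho)=2\theta\rho\le1 .
\end{equation}
For $R$ large we have $\rho<R/4$ and $B_{2\rho}(y)\subset B_{R/2}$.

\smallskip
\noindent{\it Step 4: proof of \eqref{p1}.} Let $r\le2\rho$. By \eqref{wprop} and \eqref{stop}, $B_r(y)$ contains a set where $w\ge\frac34\theta r$ and a set where $w\le\frac14\theta r$, each of measure at least $c(\theta r)^n$. The Poincar\'e inequality for $w^{3/2}$ gives
$$\int_{B_r(y)}w|\nabla w|^2\,dx\ge c\,r^{-2}(\theta r)^{n+3}.$$
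Since $w(x)\le|x-y|$, we obtain for $R$ large
$$\int_{B_r(y)}w\,\big(|\nabla w|^2-\delta\big)\,|x-y|^{2-n}\,dx\ge(c\,\theta^{n+3}-C\delta)\,r^3\ge0 .$$
So Lemma \ref{key}(i) applies at $y$ with $f=|\nabla w|^2-\delta$. If $\theta$ is small, it gives
$$\kappa^\rho_\sigma(y)\le\frac\omega{2(1+\sigma)}\,\rho^{-\sigma}\log(8n\theta^2)\le\frac\omega4\,\rho^{-\sigma}\log(8n\theta^2)\le-K\rho^{-\sigma}.$$

\smallskip
\noindent{\it Step 5: proof of \eqref{p2}.} By \eqref{stop} there is $z\in\overline{B_{\rho/2}(y)}$ with $w(z)\ge\theta\rho/2$. We use $\Delta w\ge-\delta$ and the mean value inequality in $B_{\rho/2}(z)\subset B_\rho(y)$. Since $w\le2\theta\rho\chi_E$ there, we find
$$\frac{\theta\rho}2\le C\theta\rho\,\frac{|E\cap B_\rho(y)|}{\rho^n}+\delta\rho^2 .$$
For $R$ large, $\delta\rho\le\delta/\theta\le\theta/4$. This proves \eqref{p2} with $c_0$ depending only on $n$.

\smallskip
\noindent{\it Step 6: proof of \eqref{p3}.} By \eqref{at} and the inequality $1-e^{-s}\ge s/2$ on $[0,1]$,
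$$v(x_0)=2\psi(x_0)+2(1-e^{-a-t})\ge2\psi(x_0)+a+t .$$
The Harnack inequality in $B_t(x_0)$ gives $v(y+s\nu)\ge2^{1-n}v(x_0)s/t$ for $0<s<t$. Hence
\begin{equation}\label{hopf}
p\ge2^{1-n}\,v(x_0)/t\ge2^{1-n},
\end{equation}
and $p\ge K/R$ for $R$ large.

Next, $w\ge w_0-a$ implies $Z\ge e^{-a-w}\ge1-a-w$, that is, $v\le2(\psi+a+w)$. In $B_{2\rho}(y)$ we have $|x-x_0|\le4\rho$, so for $R$ large
$$\psi(x)\le2\psi(x_0)+256\rho^2R^{-2}\le2\psi(x_0)+\theta\rho .$$
Using \eqref{stop} and \eqref{hopf} we conclude that
$$\sup_{B_{2\rho}(y)}v\le2v(x_0)+6\theta\rho\le2^npt+6\theta\rho\le2^{n+3}\theta\rho\,p .$$
This gives \eqref{p3} if $2^{n+3}\theta\le1/K$.
\end{proof}

\noindent{\it Proof of Theorem \ref{Lip}.}
Assume first that $M:=\sup_{B_1}|u|$ is finite. We claim that
\begin{equation}\label{claim}
u^+(0)\le NM\,d(0),
\end{equation}
where $N=N(n,K)$ and $K$ is a large dimensional constant. If not, let $y$, $\rho$ and $p$ be given by Proposition \ref{point} for $v=u^+$. By Proposition \ref{known}(c), $\p E$ is $C^{1,\gamma}$ near $y$. Thus $u^\pm$ are $C^{1,\gamma}$ up to the boundary of their phases near $y$, and $0<p=|\nabla u^+(y)|<\infty$. Let $q:=|\nabla u^-(y)|$. By the monotonicity formula of \cite[Lemma 5.1]{acf}, the quantity
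$$\frac1{r^4}\int_{B_r(y)}\frac{|\nabla u^+|^2}{|x-y|^{n-2}}\,dx\int_{B_r(y)}\frac{|\nabla u^-|^2}{|x-y|^{n-2}}\,dx$$
is nondecreasing in $r$. It tends to $c\,p^2q^2$ as $r\to0$, and it is at most $CM^4$ for $r=1/4$. Hence $pq\le CM^2$, and \eqref{p3} gives $q\le Cp/K^2$.

We now combine Proposition \ref{known}(c) with \eqref{p1} and with Lemma \ref{tail}, which applies by \eqref{p2}. Using \eqref{p3} once more, we obtain
$$\Big(1-\frac C{K^4}\Big)p^2\le p^2-q^2\le\kappa_\sigma(y)\le(C-K)\rho^{-\sigma}+\frac C{K^2}\,p^2 .$$
This is impossible if $K$ is large, depending only on $n$, and \eqref{claim} is proved.

If $0\in E$, then $u$ is nonnegative and harmonic in $B_{d(0)}$, so
$$|\nabla u(0)|\le n\,u(0)/d(0)\le nNM .$$
For a general minimizing pair we apply this bound, after the rescaling \eqref{res}, in the balls $B_{1/4}(x)$ with $x\in E\cap B_{1/2}$. We do the same for $(-u,E^c)$. Since $|u|$ is subharmonic, we get
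$$|\nabla u|\le C\sup_{B_{3/4}}|u|\le C\|u\|_{L^2(B_1)}\qquad\mbox{in }B_{1/2}\setminus\p E .$$
As $u$ is continuous and vanishes on $\p E$, it is Lipschitz in $B_{1/2}$ with the same bound. The local Lipschitz continuity in $B_1$ follows by rescaling.\qed

\medskip
\noindent{\it Proof of Theorem \ref{Dom}.}
Suppose that $M:=\sup_{B_1}v$ is finite, and take $K:=\omega/\sigma+\Lambda+1$. If $v(0)>NMd(0)$, Proposition \ref{point} gives a point $y$ with an interior tangent ball at which
$$\kappa_\sigma(y)\le\Big(\frac\omega\sigma-K\Big)\rho^{-\sigma}<-\Lambda .$$
This contradicts the hypothesis, so $v(0)\le NMd(0)$. The hypothesis is preserved when smaller balls are rescaled to $B_1$, and we conclude as in the previous proof.\qed

\begin{remark}\label{notC1}
Let $\Pi:=\{x_n>0\}$, and let $(u,E)$ minimize $J_{B_1}$ with $u=\eps x_n^+$ on $\p B_1$ and $E=\Pi$ outside $B_1$. Then $u\ge0$ and $u\not\equiv0$. If $u$ were positive in all of $B_1$, comparison with $(\eps x_n^+,\Pi)$ would give
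$$\Per(\Pi\cup B_1,B_1)\le\Per(\Pi,B_1)+C\eps^2 .$$
This is false for small $\eps$, because $\Pi$ is the only minimizer of $\Per(\cdot,B_1)$ with its exterior datum \cite[Section 5]{crs}. So some ball in $\{u>0\}$ touches $\{u=0\}$ inside $B_1$. By Hopf's lemma, the nonnegative function $u$ is not differentiable at the contact point.
\end{remark}

\section{Proof of Theorem \ref{Sing}}\label{S4}

Let $(\bar u,\bar E)$ be a minimizing cone. The function $\bar u$ is homogeneous of degree $1-\sigma/2<1$, and it is Lipschitz near the origin by Theorem \ref{Lip}. Hence $\bar u\equiv0$ and $\bar E$ is $\sigma$-minimal. The converse is clear.

The rest is Federer's argument, see \cite[Chapter 11]{g}. For a set $F$ that is $\sigma$-minimal in $\R^n$, the dimension reduction of \cite[Section 10]{crs} shows that the singular set $\Sigma_F$ is empty if $n<n_\sigma$, and that otherwise
\begin{equation}\label{fed}
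\HH^m(\Sigma_F)=0\qquad\mbox{for all }m>n-n_\sigma .
\end{equation}

Let $(u,E)$ be a minimizing pair with $0\in\Sigma$, and let $r_k\to0$. By Theorem \ref{Lip}, $u_{r_k}\to0$ locally uniformly. Along a subsequence, $E_{r_k}$ converges to a $\sigma$-minimal cone $F$ in the sense of Lemma \ref{cpt}. We claim that
\begin{equation}\label{usc}
z_k\in r_k^{-1}\Sigma,\quad z_k\to z\qquad\Longrightarrow\qquad z\in\Sigma_F .
\end{equation}
Indeed, $z\in\p F$. If $z$ were regular, there would be a small $r>0$ such that $E_{r_k}$ is flat in $B_r(z_k)$ for all large $k$. Since $u_{r_k}\to0$, Proposition \ref{known}(b) would show that $z_k$ is regular.

If $n<n_\sigma$, then \eqref{usc} with $z_k=0$ gives a contradiction, so $\Sigma$ is empty. Suppose that $n=n_\sigma$ and that $y_k\in\Sigma\setminus\{0\}$ tend to $0$. Taking $r_k=|y_k|$, we find a point of $\Sigma_F$ on $\p B_1$. Then $\Sigma_F$ contains a ray, in contradiction with \eqref{fed}. So $\Sigma$ is discrete.

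Now let $n\ge n_\sigma$ and suppose that $\HH^m(\Sigma)>0$ for some $m>n-n_\sigma$. There are a point of $\Sigma$, which we take as the origin, and radii $r_k\to0$ such that the Hausdorff content satisfies $\HH^m_\infty(\Sigma\cap\overline{B_{r_k}})\ge c\,r_k^m$ with $c>0$. By \eqref{usc}, every open set that contains $\Sigma_F\cap\overline{B_1}$ also contains $r_k^{-1}\Sigma\cap\overline{B_1}$ for large $k$. Hence $\HH^m_\infty(\Sigma_F)\ge c$, which contradicts \eqref{fed}.

Finally, let $\mathcal C\subset\R^{n_\sigma}$ be a $\sigma$-minimal cone that is singular at its vertex. By \cite[Theorem 10.1]{crs}, the pair $(0,\mathcal C\times\R^{n-n_\sigma})$ is minimizing. Its singular set contains $\{0\}\times\R^{n-n_\sigma}$, so the bound is attained.\qed

\begin{remark}
Singularities also occur when $E=\{u>0\}$ and both phases are present. For $n\ge8$ let
$$u(x):=x_1^2+\dots+x_4^2-x_5^2-\dots-x_8^2,\qquad E:=\{u>0\}.$$
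The function $u$ is harmonic and $E$ is $\sigma$-minimal by \cite{np,dpw}, so $(u,E)$ minimizes the two terms of \eqref{J} separately. Here $\Sigma$ has dimension $n-8$, which is the largest possible value when $\sigma$ is close to $1$.
\end{remark}

\section{A Liouville theorem}\label{S5}

In this section we use the equality case of Lemma \ref{key} to show that harmonic functions in a nontrivial $\sigma$-minimal set grow faster than linearly.

\begin{prop}\label{liou}
Let $F$ be $\sigma$-minimal in $\R^n$, with $\p F\ne\emptyset$, and assume that $F$ is not a half-space. If $v\ge0$ is globally Lipschitz, harmonic in $F$ and zero outside $F$, then $v\equiv0$.
\end{prop}

\begin{proof}
Suppose that $v\not\equiv0$, and let $d$ be the distance to $F^c$. We normalize $v$ so that $\sup_Fv/d=1$, and we choose $x_k\in F$ with $v(x_k)/d(x_k)\to1$. Let $t_k:=d(x_k)$ and let $y_k\in\p F$ be a point closest to $x_k$.

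For fixed $k$, the set $F$ cannot be flat in $B_{2^jt_k}(y_k)$ for all integers $j\ge0$. Otherwise Proposition \ref{known}(b), rescaled, would show as $j\to\infty$ that the normal to $\p F$ is constant. Let $j_k\ge0$ be the first integer for which flatness fails, and set
$$r_k:=2^{j_k}t_k,\qquad F_k:=\frac{F-y_k}{r_k},\qquad v_k(x):=\frac{v(y_k+r_kx)}{r_k},\qquad\nu_k:=\frac{x_k-y_k}{t_k}.$$
With $\tau_k:=2^{-j_k}$ we have
\begin{equation}\label{near}
v_k(\tau_k\nu_k)/\tau_k\to1 .
\end{equation}
After passing to a subsequence and rotating, we may assume that $\nu_k\to e_n$, that $\tau_k\to\tau\in[0,1]$, that $F_k\to F_\infty$ as in Lemma \ref{cpt}, and that $v_k\to v_\infty$ locally uniformly. The set $F_\infty$ is $\sigma$-minimal and $0\in\p F_\infty$. It is not a half-space, because $F_k$ is not flat in $B_1$. The function $v_\infty$ is subharmonic, and $0\le v_\infty\le d_\infty$, where $d_\infty$ is the distance to $F_\infty^c$. Therefore
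$$w(x):=\sup_{\xi\in\R^n}\big(v_\infty(x+\xi)-|\xi|\big)$$
is subharmonic and satisfies $|\nabla w|\le1$ and $v_\infty\le w\le d_\infty$. We claim that
\begin{equation}\label{touch}
w(x)\ge x_n-o(|x|),\quad\mbox{and $F_\infty$ contains a ball }B_t(te_n).
\end{equation}

If $\tau>0$, then \eqref{near} gives $v_\infty(\tau e_n)=\tau$. Hence $d_\infty(x)\ge w(x)\ge\tau-|x-\tau e_n|$, and \eqref{touch} follows.

If $\tau=0$, then $j_k\ge1$ for large $k$, so $F_k$ is flat in $B_{1/2}$. Thus the sets $\p F_k\cap B_{1/4}$ are uniformly $C^{1,\gamma}$ graphs, with inner normal $\nu_k$ at the origin. By the boundary Schauder estimates there are $p_k\ge0$ such that
$$|v_k(x)-p_k(x\cdot\nu_k)^+|\le C|x|^{1+\gamma}\qquad\mbox{in }B_{1/8},$$
with $C$ independent of $k$. By \eqref{near}, $p_k\to1$, and so $w\ge v_\infty\ge x_n-C|x|^{1+\gamma}$ in $B_{1/8}$. Moreover, $\p F_\infty$ is a $C^{1,\gamma}$ graph near the origin, with inner normal $e_n$. It is then smooth near the origin by \cite{crs,bfv}, and \eqref{touch} follows in this case too.

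By Proposition \ref{known}(c) for the pair $(0,F_\infty)$, the curvature of $F_\infty$ at the origin is nonnegative. Lemma \ref{key}(ii), with $f=0$, now shows that $F_\infty$ is a half-space. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{C1b}}\label{S6}

We show that the gradient decays at every scale at which the free boundary is not flat. In this section the constants depend on $n$ and $\sigma$.

\begin{lemma}\label{decay}
There is $\eta\in(0,1/4)$ with the following property. Let $(u,E)$ be a minimizing pair in $B_{1/\eta}$, with $0\in\p E$ and $|\nabla u|\le\eta$. If $E$ is not flat in $B_1$, then
$$\|\nabla u^+\|_{L^\infty(B_1)}\le\frac12\,\|\nabla u^+\|_{L^\infty(B_{1/\eta})}.$$
\end{lemma}

\begin{proof}
Suppose that the statement fails for pairs $(u_k,E_k)$ and constants $\eta_k\to0$. The functions
$$v_k:=u_k^+\big/\|\nabla u_k^+\|_{L^\infty(B_{1/\eta_k})}$$
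satisfy $v_k(0)=0$, $|\nabla v_k|\le1$ and $\|\nabla v_k\|_{L^\infty(B_1)}>1/2$. Since $u_k\to0$ locally uniformly, Lemma \ref{cpt} applies. Along a subsequence, $E_k$ converges to a $\sigma$-minimal set $F$ with $0\in\p F$, which is not a half-space. Also, $v_k$ converges locally uniformly to a Lipschitz function $v\ge0$ that is harmonic in $F$ and zero outside $F$. By Proposition \ref{liou}, $v\equiv0$.

By Proposition \ref{known}(c), the curvature of $E_k$ is at least $-\eta_k^2\ge-1$ at the points of $\p E_k\cap B_2$ with an interior tangent ball. Theorem \ref{Dom} then gives
$$\|\nabla v_k\|_{L^\infty(B_1)}\le C\|v_k\|_{L^2(B_2)}\to0,$$
which is a contradiction.
\end{proof}

\noindent{\it Completion of the proof of Theorem \ref{C1b}.}
By symmetry it is enough to consider the phase $E$. Let $\ell:=\|\nabla u\|_{L^\infty(B_{7/8})}$, which is at most $C\|u\|_{L^2(B_1)}$ by Theorem \ref{Lip} and a covering argument. We fix $r_0\le\eta/8$ such that $r_0^{\sigma/2}\ell\le\eta$, and we set
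$$r_j:=\eta^jr_0,\qquad\beta:=\min\Big\{\gamma,\ \frac{\log2}{\log(1/\eta)}\Big\}.$$

Let $y\in\p E\cap B_{3/4}$. For each $j\ge0$, the rescaling \eqref{res} of $(u,E)$ around $y$ with factor $r_j$ is minimizing in $B_{1/\eta}$, and its gradient is bounded there by $\eta$. Let $j_*$ be the first $j\ge0$ such that $E$ is flat in $B_{r_j}(y)$, and let $\rho:=r_{j_*}$. If there is no such $j$, we set $j_*:=\infty$ and $\rho:=0$. By Proposition \ref{known}(b), this is the case when $y\in\Sigma$. Applying Lemma \ref{decay} at the scales $r_j$ with $j<j_*$, we find
\begin{equation}\label{large}
\|\nabla u^+\|_{L^\infty(B_r(y))}\le C\ell\,(r/r_0)^\beta\qquad\mbox{for }\rho\le r\le r_0,\ r>0 .
\end{equation}

If $\rho=0$, we define $A(y):=0$. If $\rho>0$, then $\p E\cap B_{\rho/2}(y)$ is a $C^{1,\gamma}$ graph with scale-invariant bounds, and we define $A(y):=\nabla u^+(y)$. In this case the boundary Schauder estimates and \eqref{large} give $|A(y)|\le C\ell(\rho/r_0)^\beta$ and
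$$|\nabla u(x)-A(y)|\le C\ell\,(\rho/r_0)^\beta\big(|x-y|/\rho\big)^\gamma\qquad\mbox{for }x\in E\cap B_{\rho/4}(y).$$
Together with \eqref{large}, this shows that in both cases
\begin{equation}\label{ptw}
|\nabla u(x)-A(y)|\le C\ell\,\big(|x-y|/r_0\big)^\beta\qquad\mbox{for }x\in E\cap B_{r_0}(y).
\end{equation}

Now let $x,x'\in E\cap B_{1/2}$ and let $s:={\rm dist}(x,\p E)$. We claim that
$$|\nabla u(x)-\nabla u(x')|\le C\ell\,\big(|x-x'|/r_0\big)^\beta .$$
If $s\ge r_0/2$ or $|x-x'|\ge r_0/2$, this follows from $|\nabla u|\le\ell$ and the interior estimates for harmonic functions. Otherwise, let $y\in\p E$ be a point closest to $x$. If $|x-x'|\ge s/2$, we apply \eqref{ptw} at $x$ and at $x'$. If $|x-x'|<s/2$, we apply the interior gradient estimate to the harmonic function $\nabla u-A(y)$, which is bounded by $C\ell(s/r_0)^\beta$ in $B_s(x)$. This proves the claim. By \eqref{ptw}, the extension of $\nabla u$ equals $A$ on $\p E\cap B_{1/2}$, so it vanishes on $\Sigma\cap B_{1/2}$.\qed

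\section{Proofs of Lemmas \ref{key} and \ref{tail}}\label{S7}

We write $\av{g}_r$ for the average of $g$ on $\p B_r$. We need the following estimate of Friedland and Hayman \cite[Theorems 2 and 3]{fh}, which relies on the symmetrization result of \cite{sp}; see also \cite[Section 5]{acf}. If an open subset of $\p B_1$ has measure $S\omega$, with $0<S<1$, and its first Dirichlet eigenvalue is written as $\alpha(\alpha+n-2)$ with $\alpha\ge0$, then
$$\alpha\ge2(1-S)\quad\mbox{if }S\ge\tfrac14,\qquad\alpha\ge\tfrac12\log\tfrac1{4S}+\tfrac32\quad\mbox{if }S\le\tfrac14 .$$
Since $\log(1/s)\ge1-s$, we have $\alpha\ge2(1-S)$ in both ranges. Consequently, if $g\ge0$ is Lipschitz on $\p B_r$ and $\av{\chi_{\{g>0\}}}_r\le S\le1$, then its tangential gradient satisfies
\begin{equation}\label{FH}
r^2\av{|\nabla_\tau g|^2}_r\ge\alpha(\alpha+n-2)\,\av{g^2}_r\qquad\mbox{with }\alpha:=2(1-S).
\end{equation}

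\medskip
\noindent{\it Proof of Lemma \ref{key}.}
Let
$$h(r):=\av{\chi_E-\chi_{E^c}}_r\in[-1,1],\qquad X(r):=\int_0^rh(s)\,s^{-1-\sigma}\,ds .$$
The interior ball gives $h(s)\ge-Cs/t$. So $X$ is well defined with values in $(-\infty,\infty]$, and $\kappa^r_\sigma(0)=-\omega X(r)$. If $X=\infty$ there is nothing to prove. We may therefore assume that
\begin{equation}\label{abs}
\int_0^\infty|h(s)|\,s^{-1-\sigma}\,ds<\infty .
\end{equation}
For $0<r<R$ we define
$$D(r):=\int_0^rs\,\av{|\nabla w|^2}_s\,ds=\frac1\omega\int_{B_r}\frac{|\nabla w|^2}{|x|^{n-2}}\,dx,\qquad I(r):=\frac{4D(r)}{r^2}>0,$$
$$\Theta(r):=\int_0^rh(s)\,\frac{ds}s,\qquad\bar h(r):=\frac2{r^2}\int_0^rs\,h(s)\,ds .$$
The normalization is such that $I\equiv1$ when $w=x_n^+$.

\smallskip
\noindent{\it Step 1: behavior at the origin.} By \eqref{abs}, $E$ has density $1/2$ at the origin. Since $E\supset B_t(te_n)$, the sets $r^{-1}E$ converge in $L^1_{\rm loc}$ to $\{x_n>0\}$ as $r\to0$. Any limit of the functions $w(rx)/r$ is therefore zero in $\{x_n\le0\}$. It is also $1$-Lipschitz and not smaller than $x_n$, so it equals $x_n^+$. By the lower semicontinuity of the weighted Dirichlet integral,
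\begin{equation}\label{zero}
w(rx)/r\to x_n^+\mbox{ locally uniformly},\qquad\liminf_{r\to0}I(r)\ge1 .
\end{equation}

\smallskip
\noindent{\it Step 2: the lower bound for $I$.} The function $g(r):=\frac12\av{w^2}_r$ is locally Lipschitz, and $g'=\av{w\,\p_rw}_r$ a.e. We test the inequality $\Delta(w^2/2)\ge|\nabla w|^2+wf$ with radial functions and obtain
$$\big(rg'+(n-2)g\big)'\ge r\,\av{|\nabla w|^2+wf}_r$$
in the sense of distributions on $(0,R)$. We have $|rg'+(n-2)g|\le Cr^2$. So, integrating from $0$ and using \eqref{fcond},
\begin{equation}\label{Dg}
D(r)\le rg'(r)+(n-2)g(r)\qquad\mbox{for a.e. }r .
\end{equation}
For a.e. $r$, the set $\{w>0\}$ occupies at most the fraction $S=(1+h(r))/2$ of $\p B_r$. We apply \eqref{FH} with $\alpha=1-h(r)\ge0$, and then \eqref{Dg}:
\begin{align}
rD'(r)=r^2\av{|\nabla w|^2}_r&\ge\av{(r\p_rw)^2}_r+\alpha(\alpha+n-2)\av{w^2}_r\nonumber\\
&=\av{(r\p_rw-\alpha w)^2}_r+2\alpha\big(rg'+(n-2)g\big)\nonumber\\
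&\ge\av{(r\p_rw-\alpha w)^2}_r+2(1-h(r))\,D(r).\label{carl}
\end{align}
Hence $(\log I)'\ge-2h(r)/r$ a.e. By \eqref{zero} this gives
\begin{equation}\label{low}
\log I(r)\ge-2\,\Theta(r).
\end{equation}

\smallskip
\noindent{\it Step 3: the upper bound for $I$.} Since $|\nabla w|\le\chi_E$ a.e., we have $\av{|\nabla w|^2}_s\le(1+h(s))/2$ for a.e. $s$, and so
\begin{equation}\label{up}
I(r)\le1+\bar h(r).
\end{equation}
Combining \eqref{low} and \eqref{up}, we find
\begin{equation}\label{G}
G(r):=2\,\Theta(r)+\bar h(r)\ge I(r)-1-\log I(r)\ge0 .
\end{equation}

\smallskip
\noindent{\it Step 4: integration against the kernel.} By \eqref{abs} and Fubini's theorem,
$$\int_0^r\frac{\Theta(s)}{s^{1+\sigma}}\,ds=\frac{X(r)-r^{-\sigma}\Theta(r)}\sigma,\qquad\int_0^r\frac{\bar h(s)}{s^{1+\sigma}}\,ds=\frac{2X(r)-r^{-\sigma}\bar h(r)}{2+\sigma}.$$
These two formulas give the identity
\begin{equation}\label{id}
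4(1+\sigma)X(r)=r^{-\sigma}\big(4\,\Theta(r)+\sigma G(r)\big)+\sigma(2+\sigma)\int_0^r\frac{G(s)}{s^{1+\sigma}}\,ds .
\end{equation}

Let $R=2\rho$. From \eqref{id}, \eqref{G} and \eqref{low} we get
$$\kappa^\rho_\sigma(0)=-\omega X(\rho)\le-\frac\omega{1+\sigma}\,\rho^{-\sigma}\,\Theta(\rho)\le\frac\omega{2(1+\sigma)}\,\rho^{-\sigma}\log I(\rho).$$
Since $D$ is nondecreasing, integrating \eqref{Dg} over $(\rho,2\rho)$ gives
$$\rho D(\rho)\le2\rho\,g(2\rho)-\rho\,g(\rho)+(n-3)\int_\rho^{2\rho}g\,dr\le\frac{n\rho}2\,\sup_{B_{2\rho}}w^2 .$$
Thus $I(\rho)\le2n\rho^{-2}\sup_{B_{2\rho}}w^2$, and (i) is proved.

Let $R=\infty$. The functions $\Theta$ and $G$ grow at most logarithmically, so letting $r\to\infty$ in \eqref{id} we obtain
$$\kappa_\sigma(0)=-\frac{\omega\,\sigma(2+\sigma)}{4(1+\sigma)}\int_0^\infty\frac{G(s)}{s^{1+\sigma}}\,ds\le0 .$$
If $\kappa_\sigma(0)=0$, then $G\equiv0$, and $I\equiv1$ by \eqref{G}. Hence $rD'=2D$, and \eqref{carl} becomes
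$$2h(r)D(r)\ge\av{(r\p_rw-\alpha w)^2}_r\ge0\qquad\mbox{for a.e. }r .$$
Since $X(\infty)=0$, it follows that $h=0$ a.e., and then that $r\p_rw=w$ a.e. So $w$ is homogeneous of degree $1$, and $w=x_n^+$ by \eqref{zero}. Thus $E\supset\{x_n>0\}$ up to a null set. As $h=0$ a.e., the two sets agree up to a null set, and (ii) is proved.\qed

\medskip
\noindent{\it Proof of Lemma \ref{tail}.}
By \eqref{res} we may assume that $\rho=1$. Let $T$ be the integral to be estimated. We have $T\le\omega/\sigma$, so we may also assume that $\sigma\le1/2$.

Let $A:=E\cap B_1$, and let $\zeta\in C^\infty_c(B_{3/2})$ be a cutoff function with $0\le\zeta\le1$ and $\zeta=1$ in $B_1$. The pair $(u-\zeta u^+,E\setminus A)$ is admissible. By minimality and the Caccioppoli inequality for the subharmonic function $u^+$,
\begin{equation}\label{comp}
L(A,E^c)-L(A,E\setminus A)\le\int_{B_{3/2}}\big|\nabla\big((1-\zeta)u^+\big)\big|^2\,dx\le C\sup_{B_2}(u^+)^2 .
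\end{equation}
The left-hand side is at least
$$\int_A\int_{B_2^c}\frac{\chi_{E^c}(z)-\chi_E(z)}{|x-z|^{n+\sigma}}\,dz\,dx-L(B_1,B_2\setminus B_1).$$
For $x\in B_1$ and $|z|\ge2$ we have $\big||x-z|^{-n-\sigma}-|z|^{-n-\sigma}\big|\le C|z|^{-n-1}$. The annulus $B_2\setminus B_1$ contributes at most $C$ to $|T|$. So the inner integral is at least $T-C$. For $x,z\in B_2$ we have $|x-z|^{-n-\sigma}\le2|x-z|^{-n-1/2}$, and therefore $L(B_1,B_2\setminus B_1)\le C$. All these constants depend only on $n$. Now \eqref{comp} gives
$$|A|\,(T-C)\le C+C\sup_{B_2}(u^+)^2,$$
and the lemma follows because $|A|\ge c_0$.\qed

\end{document}
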